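\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e_1}
\newcommand{\bP}{\mathbf P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\bG}{\mathbb G}
\newcommand{\bD}{\mathbb D}
\newcommand{\ee}{\mathrm e}
\numberwithin{equation}{section}

\begin{document}
\title[Pinch--Off of Perturbed Cylinders]{On the Finite--Time Pinch--Off of Small
Perturbations of Cylinders via Surface Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Rayleigh--Plateau instability can drive the surface diffusion flow all
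the way to pinch--off. Every cylinder in $\R^3$ has periodic perturbations, arbitrarily
small in any $C^k$ norm, which remain smooth and embedded until their radius vanishes, in
finite time, at one point in each period. This follows from a result on unduloids: each of
them is the limit, as $t\to-\infty$, of an ancient solution that pinches off. The proof
combines a fixed point index argument with estimates for slowly modulated unduloids and for
chains of spheres. The estimates remain uniform as one neck closes.
\end{abstract}
\maketitle

\section{Introduction}

A family of surfaces $\Gamma(t)\subset\R^3$ moves by surface diffusion if
\begin{equation}\label{SDF}
 V=\Delta_{\Gamma(t)}H .
\end{equation}
Here $V$ is the outward normal velocity, and $H$ is the sum of the principal curvatures,
positive on spheres. Enclosed volume is conserved, and area is dissipated at the rate
$\int|\nabla H|^2$. The equation has order four and obeys no comparison principle.

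The law \eqref{SDF} is due to Mullins \cite{Mu}. For well--posedness and the stability of
equilibria we refer to Escher, Mayer, and Simonett \cite{EMS}, Wheeler \cite{Wh12}, and
LeCrone, Shao, and Simonett \cite{LSS}. This article concerns the cylinder
\[
 \mathcal C_r=\{(x,y,z)\in\R^3: y^2+z^2=r^2\}.
\]
Nichols and Mullins \cite{NM} predicted in 1965 that small long--wave perturbations of
$\mathcal C_r$ grow until the surface breaks. The prediction is supported by the
computations of Coleman, Falk, and Moakher \cite{CFM} and by the asymptotic and numerical
study of Bernoff, Bertozzi, and Witelski \cite{BBW}.

The two ends of this process have been treated rigorously. LeCrone and Simonett
\cite{LS13,LS16} proved that, under $2\pi$--periodic perturbations, $\mathcal C_r$ is stable
for $r>1$ and unstable for $r<1$. Their instability theorem says that some solutions leave a
small neighborhood of the cylinder. Wheeler \cite{Wh26} recently constructed, with computer
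assistance, the conical self--similar neck studied in \cite{BBW}. He used it to produce
closed surfaces that pinch off, starting from data which already contain such a neck. To our
knowledge, no solution starting near a cylinder has been shown to become singular.

The main results of this paper are the following.
\begin{itemize}
\item[(a)] Given $r$, $k$ and $\varepsilon$, and any sufficiently long axial period, there
is a periodic perturbation of $\mathcal C_r$ of size less than $\varepsilon$ in $C^k$ whose
flow pinches off in finite time (Theorem~\ref{Cyl}).
\item[(b)] Every unduloid is the backward limit of a periodic ancient solution which stays
embedded and pinches off in finite time, at one point in each period (Theorem~\ref{Anc}).
\end{itemize}
These are existence results. We do not show that typical perturbations pinch off, and our
necks are catenoidal rather than conical.

The idea is to cross the nonlinear regime along the family of unduloids, which joins the
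cylinder to a chain of tangent spheres. Long modulations of an unduloid have one unstable
direction, and we show in section 2 that this direction always changes the shape of the
unduloid. A sequence of weak modulations on shorter and shorter scales can therefore turn a
nearly cylindrical surface, locally, into a chain of spheres with very small necks
(section 4). In such a chain, an exchange of volume between neighboring spheres closes one
neck (section 5).

Along the way a very large number of faster instabilities must stay dormant. To arrange
this, we pose in section 3 a time--periodic problem with a source that acts only for $t>0$.
For $t<0$ its solutions solve \eqref{SDF}, and they carry exactly those unstable modes which
the source later removes. In section 6 we increase the source, and show that the solutions
can only cease to exist because a neck closes at a time $t\le0$.

Several of the tools are borrowed. Slow modulation of periodic states goes back to Whitham
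\cite{Whi}, and slow passage along a curve of unstable equilibria is used in control theory
by Coron and Tr\'elat \cite{CoT}. Section 4 follows the compactness method of Avellaneda and
Lin \cite{AL}, and the proof of Proposition~\ref{Fast} follows Simon's scaling method
\cite{Si}.

\section{Surface Diffusion Flow near Unduloids}

\subsection{Geometry of the Profile Curve}
Consider the surface of revolution about the $x$--axis with radius $u(x)>0$. Let $s$ be
arclength on the graph of $u$, and put $\theta=\arctan u_x$, $w=u^2/2$ and $d\zeta=ds/u$.
The principal curvatures are $\kappa_1=\cos\theta/u$ and $\kappa_2=-\theta_s$. We define the
\emph{current} $J$, the \emph{force} $F$ (the flux of \cite{KKS}), and
\[
 J=uH_s,\quad F=u\cos\theta-Hw,\quad \bp=(H,F),\quad \bn=(1,-w),\quad W=u\ee^{i\theta}.
\]
Direct differentiation gives
\begin{equation}\label{ODE}
 \bp_\zeta=J\bn,\qquad W_s=i-iHW,\qquad |HW-1|^2=1-2HF .
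\end{equation}
Suppose that $H>0$ and $2HF<1$. Then the critical points of $u$ are nondegenerate, since
$|u\theta_s|^2=1-2HF$ there. At a local minimum of radius $a$ we have $a/2<F<a$. Moreover
$u\cos\theta=a+\int H\,dw\ge a$ up to the next maximum, which bounds the slope.

We shall study \eqref{SDF} with a smooth source $f(x,t)$, in the form
\begin{equation}\label{Forced}
 w_t=(J+f)_x,\qquad\text{that is,}\qquad uV=(J+f)_s .
\end{equation}
Here $u$ is even, $f$ is odd, and both are $2L$--periodic in $x$. The equation is well posed
for positive data in the little--H\"older space $bc^{4+\alpha}$. Solutions depend smoothly on
the data, and they continue as long as $u$ is bounded in that space and bounded away from
zero; see \cite[Section 3]{LS16}. (The source is a harmless lower order term.) With the
Jacobi operator $\cL=\Delta+\kappa_1^2+\kappa_2^2$, the time derivatives along normal
trajectories are
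\begin{equation}\label{Var}
 \theta_t=V_s,\qquad H_t=-\cL V,\qquad J_t=-u(\cL V)_s+(\kappa_1-\kappa_2)JV .
\end{equation}
Where $f$ is locally constant in $x$, it follows that
\begin{equation}\label{Veq}
 V_t=-\Delta\cL V+u^{-1}\big((\kappa_1-\kappa_2)JV\big)_s-HV^2 .
\end{equation}

By \emph{interior estimates} we mean the following consequences of parabolic $L_p$ and
Schauder theory \cite{So}. Suppose that on a space--time cylinder the solution is a graph
with bounded spatial $C^3$ norm and bounded velocity. Then all its derivatives are bounded on
smaller cylinders. Reading \eqref{Var} and \eqref{Veq} as linear equations for $J$ and $V$,
one then bounds all derivatives of either function by its $L_2$ norm and by norms of $f$.
These bounds hold up to the initial time if one adds the corresponding norms of the data.

\subsection{Unduloids}
If $J=0$, then $\bp$ is constant. For $H>0$ and $0<2HF<1$ we obtain the unduloid
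$HW=1-e\,\ee^{-iHs}$ of \emph{eccentricity} $e=(1-2HF)^{1/2}$. It tends to a cylinder as
$e\to0$ and to a chain of spheres as $e\to1$. Integrating over one period, set
\[
 \cU(\bp)=(v,\ell)=\Big(\oint w\,dx,\oint dx\Big),\qquad
 \bG=\oint\bn\otimes\bn\,d\zeta,\qquad \bD=(\cU'\bG)^{-1},
\]
and let $\be=(1,0)$. The matrix $\bG$ is positive definite, and $\bD$ will turn out to govern
long modulations. Part (a) of the next lemma is classical.

\begin{lemma}\label{Und}
{\rm(a)} The matrix $\cU'$ is symmetric, $\ell_F>0$ and $\det\cU'<0$. The map $\cU$ extends
continuously and injectively to $F=0$. For $H$ near $1$ and $F$ small,
$\ell_F=2\log(1/F)+O(1)$ and
\[
 (v,\ell,v_H,\ell_H)=(\tfrac{16}3,4,-16,-4)+O\big(|H-1|+F\log(1/F)\big).
\]
{\rm(b)} The matrix $\bD$ has one positive eigenvalue and one negative eigenvalue $-d_*$. Let
$\Pi$ be the eigenprojection for $-d_*$. Then the derivative of $e$ in the direction
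$(\cU')^{-1}\Pi\be$ never vanishes.
\end{lemma}

\begin{proof}
The first variation of $A=\oint u\,ds$ is $dA=H\,dv+F\,d\ell$, so $v_F=\ell_H$. Dilation gives
\begin{equation}\label{Dil}
 \cU'(-H,F)=(3v,\ell).
\end{equation}
By Delaunay's rolling construction, $\ell=4\mathsf E(e)/H$. Hence
$\ell_F=4(\mathsf K(e)-\mathsf E(e))/e^2>0$, where $\mathsf K$ and $\mathsf E$ are the complete
elliptic integrals. The asymptotic formulas follow from this and \eqref{Dil}.

A dilation multiplies $\bD$ by a positive number and conjugates it by the induced map on
$(v,\ell)$. So we may assume $H=1$. Let $I_k=\oint w^kd\zeta$. We have $dx=(F+w)\,d\zeta$ and
$w_{\zeta\zeta}=4(1-F)w-F^2-3w^2$, and therefore
\[
 \ell=FI_0+I_1,\qquad 3I_2=4(1-F)I_1-F^2I_0,\qquad 3v=(4-F)I_1-F^2I_0 .
\]
The means of $u$ and $1/u$ with respect to $s$ are $\sum\binom{1/2}{n}^2e^{2n}\ge1+e^2/4$ and
$\sum\binom{-1/2}{n}^2e^{2n}\le1+e^2/4+e^4/(4-4e^2)$. Thus
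\[
 y:=FI_0/I_1\le1-e^2+e^4/4<1 .
\]
It follows that $(-H,F)\cdot\cU'(-H,F)=F\ell-3v=-I_1(4-2F-2Fy)<0$. Since $\ell_F>0$, the matrix
$\cU'$ is indefinite, and so $\det\cU'<0$. The dilation invariant $v/\ell^3$ is then strictly
monotone in $e$, which gives injectivity.

The eigenvalues of $\bD$ are real and of opposite signs, because $\bG$ is positive definite.
If $\Pi\be=0$, then $(\cU')^{-1}\be$ is a positive multiple of $\bG\be$. This is impossible, as
$\be\cdot(\cU')^{-1}\be=\ell_F/\det\cU'<0$. The level curves of $e$ have tangent $(-H,F)$. By
\eqref{Dil} it remains to show that $(3v,\ell)$ is not an eigenvector of $\bD$, that is,
$(F,1)\cdot\bG(3v,\ell)\ne0$. We compute
\begin{align*}
 (F,1)\cdot\bG(3v,\ell)&=\ell(I_2-FI_1)-3v(I_1-FI_0)\\
 &=-\tfrac23I_1^2\big[(1-e^2)(1+y)^2-8y+4\big].
\end{align*}
The bracket decreases in $y\in[0,1]$. At $y=1-e^2+e^4/4$ it is at least
$(1-e^2)(2-e^2)^2-4+8e^2-2e^4=3e^4-e^6>0$.
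\end{proof}

\subsection{Beads}
We say that $u$ has $N$ \emph{beads} if its critical points are nondegenerate and its local
minima in $[0,L]$ are $0=x_0<\dots<x_N=L$. Extend the numbering to $j\in\Z$. We call $x_j$ a
\emph{neck}, $x_0$ the \emph{central neck}, and $[x_j,x_{j+1}]$ the $j$th bead. The maximum
point in a bead is its \emph{bulge}. Let $a_j,\bp_j,F_j,J_j,f_j$ be the values of
$u,\bp,F,J,f$ at $x_j$. With $m(x)=\int_0^xw$ and $m_j=m(x_j)$, put
\[
 \bq_j=(m_j,x_j),\qquad U_j=(v_j,\ell_j)=\bq_{j+1}-\bq_j .
\]
On the $j$th bead define
\[
 A_j=\int u\,ds,\quad D_j=\int J^2d\zeta,\quad S_j=\sup(|J|+|J_s|),\quad
 X_j=\frac1{v_j}\int xw\,dx .
\]
Note that $J_0=0$ and $\bq_0=0$. From $m_t=J+f$, and from $u=F+Hw$ at the necks, we get
\begin{equation}\label{Area}
 \dot A_j+D_j=\bp_{j+1}\cdot\dot\bq_{j+1}-\bp_j\cdot\dot\bq_j-\int fJ\,d\zeta .
\end{equation}

\section{A Forced Time--Periodic Problem}

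Fix an eccentricity $e_*\in(0,1)$. We shall choose, in this order, a small number
$\beta<(1-e_*^2)/2$, a large number $R_0$, and a large integer $K$. Set
\[
 \Lambda=\log(1/\beta),\quad \delta=1/K,\quad M=K^3,\quad r_k=M^{2(K-k)+2}\quad(1\le k\le K).
\]
We require $R_0\ge8\Lambda$. The integer $N\ge M^{2K+2}$ and the time $T\ge N^2$ are arbitrary.

\subsection{The Source Term}
Let $\phi(x,t)\not\equiv0$ be smooth, odd in $x$, of one sign for $x>0$, and supported in
$\{1\le|x|\le2,\ 1\le t\le2\}$. With the heat kernel $G(y,t)$ on $\R$, define the vector field
\begin{equation}\label{Zdef}
 \mathbf Z(\bp)=\Big(\iint G_y(y,d_*t)\,\phi(\ell y,t)\,dy\,dt\Big)(\cU')^{-1}\Pi\be .
\end{equation}
The integral does not vanish. By Lemma~\ref{Und}, $\mathbf Z$ is transversal to the level
curves of $e$, and its direction is invariant under dilations. So along an integral curve
$d\log H/de$ is a smooth function of $e\in(0,1)$. The integral curve through $(1,\beta)$
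therefore contains a point $\bp^*$ of eccentricity $e_*$. We multiply $\phi$ by a real constant
so that the time--one flow of $\mathbf Z$ takes $\bp^*$ to $(1,\beta)$. Let $\mathcal Z$ be the
arc joining these points, let $u^*$ be the unduloid with parameters $\bp^*$ and a neck at $0$,
and put $L=N\ell(\bp^*)$.

Next let $\varphi(x)$ be smooth and odd, supported in $1\le|x|\le7$, equal to $1$ near $x=4$,
and such that $\int_0^4\varphi=\int_4^8\varphi=1$. Let $\psi\ge0$ be smooth, supported in
$(0,\frac1{100})$, with integral $1$. For $\lambda\in[0,1]$, $\mu\in[0,2]$ and $|x|\le L$, the
source is
\begin{equation}\label{Source}
 f(x,t)=\lambda\sum_{k=1}^K\frac\delta{r_k}\,\phi\Big(\frac x{r_k},\frac t{r_k^2}\Big)
 +\frac{\mu\beta}2\,\varphi(x)\,\psi\Big(\frac t{32\Lambda}\Big).
\end{equation}
It vanishes for $t\le0$ and for $|x|\le1$.

\subsection{Regular and Thin Beads}
Fix a compact set $\cP\subset\{H>0,\ 0<2HF<1\}$ whose interior contains $\mathcal Z$ and the
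rectangle $|H-1|\le\beta^{1/2}$, $\beta/4\le F\le3\beta$. The $j$th bead is \emph{regular} if
\[
 \bp_j,\bp_{j+1}\in\operatorname{int}\cP\quad\text{and}\quad S_j<s_0 .
\]
Here $s_0=s_0(\cP)$ is so small that, by \eqref{ODE}, the bead is close to one period of an
unduloid, with $H$ and $1-2HF$ bounded below. The bead is \emph{thin} if
\[
 \sup|H-1|<\beta^{1/2},\qquad S_j<\beta\Lambda,\qquad \beta/4<F_j,F_{j+1}<3\beta ,
\]
with one exception: \emph{no lower bound is imposed on $F_0$ at times $t\le0$.}

In the rest of this section and in section 5, constants are independent of $\beta$ unless
stated otherwise. By \eqref{ODE}, a thin bead lies within $O(\beta^{1/2})$ of a sphere of
radius $2$. Measure $s$ from a neck of radius $a$ between thin beads. For $|s|\le4$,
\[
 W=(a+is)(1+O(s)),\qquad u\asymp a+|s|,\qquad 0<\cos\theta\le a/u+u .
\]
The equation for $W$ is linear. So a variation $(\partial a,\partial H)$ of its data gives, at
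fixed $s$,
\begin{equation}\label{VarW}
 \frac{\partial u}u+i\,\partial\theta=\frac{\partial W}W
 =\frac{\partial a}{a+is}+O\Big(|\partial a|+\Big|\int_0^s|\partial H|\Big|\Big).
\end{equation}
To compare two arcs, we integrate \eqref{VarW} along the segment joining their data.

On a thin bead the curvatures are $O(1/u)$, their derivatives are $O(1/u^2)$, and
$V=O(\beta\Lambda/u)$. Hence interior estimates apply around every point at the length scale
$u$ and the time scale $u^4$, however small $a$ is. We also note that
\begin{equation}\label{asq}
 \big|\tfrac{d}{dt}a_j^2\big|\le2S_j .
\end{equation}

\subsection{Reopening the Central Neck}
At time $0$ we shall apply a map $\mathcal K$, which keeps the central neck from closing
afterwards. Suppose that the beads with $|j|\le2\Lambda$ are thin for $-1\le t\le0$. Write
$a=a_0(0)$, $\tilde a=\max(a,\beta/2)$ and $n_0=\lceil\Lambda\rceil$. We describe $\mathcal K$ on
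$[0,L]$ in three steps.

First, solve the equation for $W$ on $0\le s\le2$, starting at $x=0$, with
\begin{equation}\label{Surg}
 \tilde W(0)=\tilde a,\qquad \tilde H(0)=H(0),\qquad \tilde H_s(s)=H_s(as/\tilde a).
\end{equation}
Second, write the old and new arcs over $\frac12\le u\le\frac32$ as $x=g(u)$ and
$x=\tilde g(u)$, and put $b=\tilde g(1)-g(1)$. Pass from $\tilde g$ to $g+b$ with a fixed cutoff
function of $u$, and translate the rest of the curve by $b$.

Third, restore length and volume. Fix a smooth function $\Sigma$ that rises from $0$ to $1$ in
$n_0$ equal steps of the same shape, located in the intervals $|x-4j-2|\le1$, $1\le j\le n_0$.
Apply the map $x\mapsto x-b\Sigma(x)$, and add to $w$ the multiple of $\Sigma'$ that restores
$\int_0^Lw$.

The map $\mathcal K$ is continuous on smooth profiles. It is the identity when $a\ge\beta/2$.

\begin{lemma}\label{SurgLem}
Let $\sigma=\beta+\sup_{-1\le t\le0}S_0(t)$. Then $b=\Lambda(\tilde a-a)+O(\sigma)$. The map
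$\mathcal K$ changes $v_0$ by $O(\sigma)$ and $X_0$ by $b+O(\sigma)$. On the modified part of bead
$0$ the new profile satisfies $|\partial_s^iV|\le C_i\sigma u^{-1-i}$ for all $i$. For
$1\le j\le n_0$, the $j$th bead is translated by $b(1-j/n_0)+O(\beta)$, and it is deformed only
away from its necks, by $O(\beta)$ in every $C^i$ norm. The later beads are unchanged.
\end{lemma}

\begin{proof}
Since $J_0=0$, interior estimates give $|\partial_s^iH_s|\le C_i\sigma(a+s)^{-i}$ for $0\le s\le2$.
By \eqref{Surg} the same bounds hold for $\tilde H$, with $\tilde a$ in place of $a$. In
particular $\tilde H-H=O(\sigma)$. Now \eqref{VarW} and $x_s=\cos\theta$ give
\[
 b=\int_a^{\tilde a}\log(1/a')\,da'+O(\sigma)=\Lambda(\tilde a-a)+O(\sigma).
\]
They also show that $u$ changes by $O(\sigma)$ and $\theta$ by $O(\sigma/s)$. This yields the
claims on $v_0$ and $X_0$, and shows that $\tilde g-g-b=O(\sigma)$ in every $C^i$ norm. The length
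and volume to be restored are $O(\beta\Lambda)$, and they are spread over $n_0$ beads.
\end{proof}

\subsection{Admissible Solutions}
Write $z=(j,t)$ and $|z|=\max(|j|,|t|^{1/2})$, with $j$ reduced modulo $2N$ to $[-N,N]$. We
consider solutions of \eqref{Forced} on $[-T,T]$ which have $N$ beads at all times and satisfy
$\int_0^Lw=Nv(\bp^*)$. There are two stages.
\begin{itemize}
\item[(I)] $\lambda\in[0,1]$ and $\mu=0$. All beads are required to be regular.
\item[(II)] $\lambda=1$ and $\mu\in[0,2]$. The solution jumps according to
$u(0^+)=\mathcal Ku(0)$. Beads are required to be regular for $|z|\ge R_0$ and thin for
$|z|\le R_0$. The time $0^+$ counts as positive.
\end{itemize}
Such a solution is \emph{admissible} if $u(T)=u(-T)$. We then extend it, together with $f$ and
$|z|$, periodically in time. In the next two sections we show that admissible solutions satisfy
all the required inequalities with room to spare.

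\section{Slowly Modulated Unduloids}

In this section $u$ is admissible. Constants may depend on $e_*$, $\beta$ and $\cP$. They do not
depend on $R_0,K,N,T,\lambda,\mu$, or on how small the central neck becomes.

\subsection{Local Estimates}
Let $Q_r(j,t)=\{(j',t'):|j'-j|\le r,\ |t'-t|\le r^2\}$. Put $\iota=0$ if $\mu=0$ and $u$ does not
jump, and $\iota=1$ otherwise. We use the measures
\[
 E(Q)=\sum\!\!\int_QD_j\,dt,\quad \Phi(Q)=\sum\!\!\int_Q\varpi\,dt,\quad
 \varpi=\sum_k\frac{\delta^2}{r_k^2}1_{\{|z|\le Cr_k\}}+\iota1_{\{|z|\le2\Lambda\}} .
\]
The constant in $\varpi$ is chosen so that $\varpi^{1/2}$ dominates $f$ and its derivatives on
neighboring beads and times. The jumps of $U_j$ and $A_j$ are bounded, and they only occur where
$\varpi\ge1$.

For $\bar\bp$ in or near $\cP$, put $\epsilon_j=|\bp_j-\bar\bp|+D_j^{1/2}$ and
\[
 \cR_j=A_j-A(\bar\bp)-\bar\bp\cdot\big(U_j-\cU(\bar\bp)\big).
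\]

\begin{lemma}\label{Local}
{\rm(a)} $|\bp_{j+1}-\bp_j|+|U_j-\cU(\bp_j)|\le CD_j^{1/2}$ and $|\cR_j|\le C\epsilon_j^2$.
Moreover $|\cU(\bp_j)-\cU(\bar\bp)|\asymp|\bp_j-\bar\bp|$.

{\rm(b)} $|\dot\bq_j(t)|^2\le C(E+\Phi)(Q_3(j,t))$. The same bound holds for $S_j(t)^2$ and
$D_j(t)$ if $\bp_j(t),\bp_{j+1}(t)\in\cP$.

{\rm(c)} For $r\ge1$, the mean square deviation of $U$ from its mean over $Q_r(z)$ is at most
$Cr^{-1}(E+\Phi)(Q_{r+5}(z))$.
\end{lemma}

\begin{proof}
(a) The quantities $\bp_j,U_j,A_j$ are bounded, so in the first two estimates we may assume that
the right side is small. Every bead has a neck at which $\bp\in\cP$. Integrating \eqref{ODE} from
there shows that the bead is $O(D_j^{1/2})$--close in $C^2$ to one period of an unduloid. It is
then $O(\epsilon_j)$--close to the unduloid $\bar\bp$, which is a critical point of $\cR_j$ among
arcs with free endpoints. The last claim follows from Lemma~\ref{Und}(a).

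(b) We have $\dot\bq_0=0$. Near every other neck the geometry is bounded and $u_{xx}\ge c$. There
$\dot x_j=-u_{xt}/u_{xx}$ and $\dot m_j=J_j+f_j+w\dot x_j$, so the claims follow from interior
estimates for $J$. If $\bp_0(t)\in\cP$, then by \eqref{asq} these estimates also apply at the
central neck. Just after a jump the right side is at least $1$, and the left side is bounded by
Lemma~\ref{SurgLem}.

(c) By (a), the Poincar\'e inequality in $j$ controls the deviation of $U$ from a smoothly weighted
spatial mean. Since $\dot U_j=\dot\bq_{j+1}-\dot\bq_j$, that mean varies in time by at most
$Cr^{-2}\sum\int|\dot\bq_j|\,dt$, plus $C/r$ if $Q_r$ contains a jump. Now use (b).
\end{proof}

\subsection{The Modulation System}

\begin{lemma}\label{Hom}
Consider a sequence of admissible solutions, cubes $Q_r(j_0,t_0)$ with $r\to\infty$, and numbers
$\kappa\to0$ with $(E+\Phi)(Q_r)\le C\kappa^2r$. If $Q_{r/2}$ contains a jump, assume that
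$\kappa^2r\to\infty$. In the variables $y=(j-j_0)/r$ and $\tau=(t-t_0)/r^2$, assume that
$rf/\kappa\to g(y,\tau)$ in $L_2$.

Then there are $\bar\bp\in\cP$ for which $(\bp_j-\bar\bp)/\kappa$ is bounded in $L_2(Q_{1/2})$. For
any sequence $\bar\bp$ with this boundedness property, along a subsequence and in $L_2(Q_{1/2})$,
\[
 (\bp_j-\bar\bp)/\kappa\to(\cU')^{-1}\hat U\ \text{ strongly},\qquad
 r\dot\bq_j/\kappa\rightharpoonup\bD\hat U_y+g\be\ \text{ weakly},
\]
where the matrices are evaluated at $\lim\bar\bp$ and
\begin{equation}\label{Mod}
 \hat U_\tau=\bD\hat U_{yy}+g_y\be .
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{Local} provides $\bar\bp$. It bounds $(U_j-\cU(\bar\bp))/\kappa$, its difference quotient
in $y$, and $r\dot\bq_j/\kappa$ in $L_2$. The rescaled jump has squared $L_2(dy)$ norm
$O(1/\kappa^2r)$. By the Aubin--Lions lemma, $(U_j-\cU(\bar\bp))/\kappa$ converges strongly to some
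$\hat U$. Also $r\dot\bq_j/\kappa$ has a weak limit $\mathbf w$, and $\hat U_\tau=\mathbf w_y$. Since
$D_j^{1/2}/\kappa\to0$ in $L_2$, Lemma~\ref{Local}(a) gives the convergence of $\bp_j$.

To identify $\mathbf w$, parametrize each bead by $x=x_j+\omega\ell_j$, $0\le\omega\le1$, and write
$m=m_j+\nu_j(\omega,t)$. Then
\[
 J+f=m_t=\bn\cdot\dot\bq_j+\dot\nu_j-\omega w\dot\ell_j .
\]
Bars will denote the corresponding functions of $\omega$ on the unduloid $\bar\bp$. By \eqref{ODE},
and arguing as in Lemma~\ref{Local}(a),
\[
 \bp_{j+1}-\bp_j=\int J\bar\bn\,d\bar\zeta+O(\epsilon_jD_j^{1/2}).
\]
Insert the formula for $J$ and replace $w$ by $\bar w$. This gives
\[
 \bp_{j+1}-\bp_j=\bG\dot\bq_j-\int f\bar\bn\,d\bar\zeta
 +\frac d{dt}\int\big(\nu_j-\bar\nu-\omega\bar w(\ell_j-\bar\ell)\big)\bar\bn\,d\bar\zeta
\]
up to an error $O(\epsilon_j(D_j^{1/2}+|\dot\bq_j|+|\dot\bq_{j+1}|))$. Multiply by $r/\kappa$. The error
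tends to zero in $L_1$, because $\epsilon_j=O(\kappa)$ in $L_2$. The last integral is $O(\epsilon_j)$
and $d/dt=r^{-2}\partial_\tau$, so that term tends to zero in distributions. We obtain
$(\cU')^{-1}\hat U_y=\bG(\mathbf w-g\be)$.
\end{proof}

\begin{lemma}\label{Decay}
There are $\vartheta\in(0,1)$ and $\delta_0,r_0,C>0$ such that, if $r\ge r_0$ and
$E(Q_r(z))\le\delta_0r$, then
\[
 E(Q_{\vartheta r}(z))\le\vartheta^2E(Q_r(z))+C\Phi(Q_r(z)).
\]
\end{lemma}

\begin{proof}
Fix a small $\vartheta$ and suppose that the claim fails. Then it fails along a sequence with
$r\to\infty$, $\kappa^2:=E(Q_r)/r\to0$ and $\Phi(Q_r)=o(E(Q_r))$. Lemma~\ref{Hom} applies with $g=0$.
The system \eqref{Mod} splits into a forward and a backward heat equation. So $\hat U$ is bounded
in $C^2(Q_{1/4})$, independently of $\vartheta$. Changing $\bar\bp$ by $O(\kappa)$, we arrange that
$\hat U(0,0)=0$.

The identity \eqref{Area} remains true with $\cR_j$ in place of $A_j$ and $\bp-\bar\bp$ in place of
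$\bp$. Test it with a cutoff function for $Q_{\vartheta r}$ supported in $Q_{2\vartheta r}$. The source
and the jump contribute $o(E(Q_r))$. By Lemmas~\ref{Local}(a) and \ref{Hom},
\[
 \limsup\frac{E(Q_{\vartheta r})}{E(Q_r)}
 \le C\iint_{Q_{2\vartheta}}\big(\vartheta^{-2}|\hat U|^2+\vartheta^{-1}|\hat U||\hat U_y|\big)
 \le C\vartheta^3 .
\]
This is a contradiction if $C\vartheta<1$.
\end{proof}

\subsection{Passage along the Family of Unduloids}

\begin{prop}[large scales]\label{Large}
Let $o(1)$ denote quantities that tend to zero as $K\to\infty$, uniformly over admissible
solutions.
\begin{itemize}
\item[(a)] For $|z|\ge R_0$ we have $\operatorname{dist}(\bp_j,\mathcal Z)+S_j\le C\iota R_0^{-1/2}+o(1)$.
If also $\lambda=1$ and $|z|\le M$, the same bound holds for $|\bp_j-(1,\beta)|$.
\item[(b)] If $\iota=0$ and $\bp_0\in\cP$ at all times, then {\rm(a)} also holds for $|z|\le R_0$.
\item[(c)] $E(Q_M(0))\le C$, and the total mass of $E$ in one space--time period is bounded
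independently of $T$.
\end{itemize}
\end{prop}

\begin{proof}
Sum \eqref{Area} over a period in $j$ and $t$. Since $|\int fJ\,d\zeta|\le C(\varpi D_j)^{1/2}$, the total
mass of $E$ is at most $C$ times that of $\Phi$, hence at most $C(\delta^2r_1+\iota)$. Put
\[
 \Omega(\rho)=\delta^2\sum_k\frac{r_k}{(r_k+\rho)^2}+\frac\iota{(1+\rho)^2}\quad(\rho\le N),\qquad
 \Omega(\rho)=\Omega(N)\quad(\rho\ge N).
\]
The $k$th term of $\varpi$ gives $Q_r(z)$ a mass of at most $C\delta^2\min(r^3/r_k^2,r_k)$, and no mass
unless $|z|\le C(r+r_k)$. Therefore
$\sum\Phi(Q_{r'}(z))/r'^2\le C\Omega(r+|z|)$, where the sum runs over $r'=\vartheta^iN\ge r$. Iterating
Lemma~\ref{Decay} downwards from $r=N$, we find
\begin{equation}\label{Morrey}
 (E+\Phi)(Q_r(z))\le Cr^2\,\Omega(r+|z|)\qquad(1\le r\le10N).
\end{equation}
The smallness hypothesis of that lemma persists down to a fixed radius, because
$r\Omega(r)\le C\delta^2+C/r$. The remaining radii only affect the constant. This proves (c).
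Lemma~\ref{Local}(b) gives $S_j^2\le C\Omega(|z|)$, which is the claim on $S_j$.

Next apply Lemma~\ref{Local}(c) and \eqref{Morrey} on dyadic cubes about a point, sum over the
scales, and use Lemma~\ref{Local}(a),(b) at the unit scale. This gives
\begin{equation}\label{Osc}
 \operatorname{osc}\{\bp_j(t):\rho\le|z|\le2\rho\}\le C(\rho\,\Omega(\rho))^{1/2}\qquad(R_0\le\rho\le N).
\end{equation}
In the same way, at each time with $N^2\le|t|\le T$ the oscillation over all $j$ is $o(1)$. The mean
of $U_j$ over $j$ is $\cU(\bp^*)$, so $\bp_j=\bp^*+o(1)$ at those times.

Put $\rho_k=M^{2(K-k)+1}$ and $\bP_k=\bp_1(-\rho_k^2)$ for $0\le k\le K$. Summing \eqref{Osc} over dyadic
$\rho$, we get $\bp_j=\bp^*+o(1)$ for $|z|\ge\rho_0$, and
\[
 |\bp_j-\bP_K|\le C\iota R_0^{-1/2}+o(1)\qquad(R_0\le|z|\le M).
\]
In case (b) the same argument covers $|z|\le R_0$. For $\rho_k\le\rho\le\rho_{k-1}$ we have
$\rho\,\Omega(\rho)\le C\delta^2\min(\rho/r_k,r_k/\rho)+1/\rho$, and $1/\rho_k\le\delta^3$. Hence
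\begin{equation}\label{Two}
\begin{aligned}
 |\bp_j-\bP_{k-1}|&\le C\delta(r_k/|z|)^{1/2}+C\delta^{3/2}&&(r_k\le|z|\le\rho_{k-1}),\\
 |\bp_j-\bP_k|&\le C\delta(|z|/r_k)^{1/2}+C\delta^{3/2}&&(\rho_k\le|z|\le r_k).
\end{aligned}
\end{equation}
We claim that, uniformly in $k$,
\begin{equation}\label{Euler}
 \bP_k=\bP_{k-1}+\delta\lambda\mathbf Z(\bP_{k-1})+o(\delta).
\end{equation}
Take any sequence of solutions and indices $k$ with $K\to\infty$, along which $\lambda$ and $\bP_{k-1}$
converge. Rescale about $z=0$ with $r=r_k$, $\kappa=\delta$ and $\bar\bp=\bP_{k-1}$. By \eqref{Morrey} and
\eqref{Two}, Lemma~\ref{Hom} applies on every bounded set. On the support of the $k$th source
$x_j/r_k\to\ell y$, and the other sources tend to zero in $L_2$. So we obtain a solution of
\eqref{Mod} on $\R^2$ with $g=\lambda\phi(\ell y,\tau)$. By \eqref{Two} it vanishes at infinity, and
$(\bP_k-\bP_{k-1})/\delta\to(\cU')^{-1}\hat U(0,0)$. Its forward component is zero for $\tau\le1$. Duhamel's
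formula for the backward component gives $\hat U(0,0)=\Pi\be\iint G_y(y,d_*\tau)\,g$. In view of
\eqref{Zdef}, this proves \eqref{Euler}.

Finally, \eqref{Euler} is Euler's scheme for $\lambda\mathbf Z$, with $K$ steps of length $1/K$, starting
at $\bp^*+o(1)$. So every $\bP_k$ lies within $o(1)$ of $\mathcal Z$, and $\bP_K=(1,\beta)+o(1)$ if
$\lambda=1$. Together with \eqref{Two}, this completes the proof.
\end{proof}

\section{Chains of Spheres}

In this section $u$ is admissible for stage (II). Given $\beta$, we take $R_0$ and $K$ so large that,
by Proposition~\ref{Large}, all beads with $|z|\le M$ are thin. We work in this region, where only
the last term of \eqref{Source} acts.

\subsection{Estimates Uniform in the Neck Size}
For $k\in\Z$, let $\chi_{j,k}=1$ if $f\not\equiv0$ on the $j$th bead during $[k,k+1]$, or if $k=0$ and
$|j|\le n_0+1$. Let $\chi_{j,k}=0$ otherwise. Then $\sum\chi_{j,k}\le C\Lambda$. Put
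\begin{align*}
 S_{j,k}&=\sup_{k<t\le k+1}S_j(t)+\beta\chi_{j,k},\\
 B_{j,k}&=\Big(\int_k^{k+1}J_j^2+(F_{j+1}-F_j)^2\,dt\Big)^{1/2}+\beta\chi_{j,k}.
\end{align*}
In an estimate at bead $j$ and time $t\in(k,k+1]$, the letter $S$ stands for the sum of $S_{j',k'}$
over $|j'-j|,|k'-k|\le3$. Interior estimates and Lemma~\ref{SurgLem} give
\begin{equation}\label{Vbound}
 |\partial_s^iV|\le C_iS\,u^{-1-i}\qquad(i\ge0).
\end{equation}
The next result says that the whole motion is controlled by the currents through the necks and the
differences of the forces. In particular, the fast instabilities of the small necks are not excited.

\begin{prop}[absence of fast modes]\label{Fast}
For every $\varepsilon>0$ there are $n$ and $C$ such that, for all small $\beta$,
\[
 S_{j,k}\le\sum_{|j'-j|\le4,\ |k'-k|\le n}\big(\varepsilon\,\ee^{-|k'-k|}S_{j',k'}+CB_{j',k'}\big),
\]
provided that all the cells involved lie in $|z|\le M$.
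\end{prop}

\begin{proof}
Otherwise there is a sequence with $\beta\to0$ along which, with $\sigma=S_{j,k}>0$,
\begin{equation}\label{Contra}
 S_{j',k'}\le C\sigma\ee^{|k'-k|},\qquad B_{j',k'}=o(\sigma)
\end{equation}
for $|j'-j|\le4$ and every fixed $k'-k$. Note that $\sigma\to0$, and that $f=o(\sigma)$ on these cells. We
shall show that $S_j(t)=o(\sigma)$ whenever $t-k$ is bounded, which is a contradiction.

\emph{Step 1: matching conditions at a neck.}
Consider a neck of the $j$th bead. Call its radius $a$ and its current $J_*$. Let $r$ be at most a small
constant, and suppose that $a(t)/r\to0$ and $t'-t=O(r^4)$, with no jump between $t$ and $t'$. By
\eqref{asq}, $\mathfrak m:=\log(r/\max(a(t),a(t')))\to\infty$. Write $[\,\cdot\,]$ for the increment from $t$
to $t'$ at fixed arclength $s$ from the neck, and put $I=\int_{-r}^r|[H]|\,ds$. We claim that
\begin{equation}\label{Match}
 [a]=o(\sigma r^3),\qquad I=O(\sigma r^2),\qquad [J_*]=o(\sigma r).
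\end{equation}

Follow the point $s=\pm r$ along its normal trajectory. By \eqref{Vbound} it moves by $O(\sigma r^3)$, and
$H$ changes by $O(\sigma r)$. By \eqref{VarW} we have $[u(\pm r)]=O(|[a]|+rI)$, and $|u_s|$ is close to $1$
there. So the point ends within $O(\sigma r^3+|[a]|+rI)$ of $s=\pm r$. On the other hand, \eqref{VarW} gives
\[
 \partial\big(x(r)-x(-r)\big)=\partial a\int_{-r}^r\frac{s^2\,ds}{(a^2+s^2)^{3/2}}
 +O\Big(r|\partial a|+r\!\int|\partial H|\Big),
\]
and the integral is at least $\mathfrak m$. Since $|H_s|\le C\sigma/u$, we conclude that
\[
 \mathfrak m|[a]|\le C(\sigma r^3+rI),\qquad |[H(\pm r)]|\le C(\sigma r+I).
\]
Next, $|J-J_*|\le C\sigma u$, so at both times
\begin{equation}\label{Hs}
 H(s)=H(r)-J_*\int_s^rd\zeta+O(\sigma r).
\end{equation}
At the central neck $J_*=0$. At any other neck $a\asymp\beta$, $|J_*|\le\beta\Lambda$ and
$r\Lambda\le C\mathfrak m$, so that \eqref{VarW} yields
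\[
 \Big|J_*\Big[\int_s^rd\zeta\Big]\Big|\le C\beta\Lambda\big(|[a]|/\beta+\Lambda I\big)\le C(\sigma r^2+I).
\]
Taking $s=-r$ in \eqref{Hs} now gives $\mathfrak m|[J_*]|\le C(\sigma r+I)$. Then \eqref{Hs} gives
$|[H]|\le C(\sigma r+I)$ for all $|s|\le r$. Hence $I\le Cr(\sigma r+I)$, and \eqref{Match} follows.

Taking $r$ fixed and using \eqref{Contra}, we see that $J_*=o(\sigma)$. So it remains to prove that
$J_s=o(\sigma)$, or equivalently $uV=o(\sigma)$.

\emph{Step 2: blow--up limits.}
Choose points on the $j$th bead at times $t_0=k+O(1)$, and let $r$ be their distance from the axis. If
$r$ does not tend to zero, we do not rescale. Otherwise we divide lengths by $r$ and $t-t_0$ by $r^4$.
Along a subsequence the surfaces converge to a static limit. The limit is the sphere of radius $2$ in
the first case. In the second case it is a catenoid if $r/a$ stays bounded, and a punctured plane if
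$r/a\to\infty$. By \eqref{Veq} and \eqref{Vbound}, the functions $V/\sigma$, respectively $rV/\sigma$,
converge smoothly to a solution of
\begin{equation}\label{Lin}
 \hat V_t=-\Delta\cL\hat V,\qquad |\partial_s^i\hat V|\le C_iu^{-1-i}.
\end{equation}
On the sphere the bound carries an extra factor $\ee^{|t|}$. We must show that $\hat V=0$.

On the plane and on the sphere, \eqref{Lin} holds in distributions across the points $u=0$. Indeed,
\eqref{Match} and \eqref{VarW} give $[\theta]=O(\sigma r^2)$ and $[J]=O(\sigma u)+o(\sigma r)$ at each fixed
value of $s/r\ne0$, with constants independent of that value. (For the sphere, take $r$ small and
fixed.) The same bounds hold along normal trajectories, since $\cos\theta\le a/u+u$ shows that $s$
changes by only $O(\sigma r^3)$ on them. By \eqref{Var}, the function $\hat g=\int_t^{t'}\hat V$ and the
function $\cL\hat g$ are thus both Lipschitz near $u=0$. So the identity
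$\Delta\cL\hat g=\hat V(t)-\hat V(t')$ extends across that point.

\emph{Step 3: the catenoid.}
We may assume that $\hat V$ is defined for all real times. This is clear unless the neck is central and
the jump occurs at a finite rescaled time. In that case rescale the solution by $a$ before the jump and
by $\tilde a$ after it. By \eqref{Surg}, and because $uV=(uH_s)_s$, the two limits agree at the time of the
jump. Together they form a solution for all times.

Put $\hat G=\cL\hat V$, so that $\hat G_t=-\cL\Delta\hat G$. The decay in \eqref{Lin} justifies integration by
parts, which gives
\[
 \frac{d^2}{dt^2}\int|\nabla\hat G|^2=4\int|\nabla\hat G_t|^2 .
\]
A bounded convex function on $\R$ is constant, so $\hat G_t=0$. Then $\hat V_t=-\Delta\hat G$ is independent
of time, and it must vanish. Hence $\hat G=0$. The axisymmetric Jacobi fields on the catenoid are spanned
by $\tanh\zeta$ and $1-\zeta\tanh\zeta$, and no nonzero combination decays. So $\hat V=0$.

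\emph{Step 4: the plane and the sphere.}
Suppose first that no jump lies at a finite rescaled time in the past, so that $\hat V$ is ancient. On the
plane, the kernel of $\partial_t+\Delta^2$ and the bound $|\hat V(t')|\le C/u$ give
$|\hat V(t)|\le C(t-t')^{-1/4}$ for all $t'<t$. Thus $\hat V=0$.

On the sphere, harmonics of degree two or more decay at a rate of at least $3/2$, so they are absent. What
remains is a stationary harmonic of degree at most one. The limit $\hat J$ of $J/\sigma$ vanishes at both
poles, and hence $\hat J=cu^2$. By \eqref{ODE} and \eqref{Contra}, $\int w\hat J\,d\zeta=0$. So $c=0$.

This settles, in particular, all points with $t_0\le0$. In the remaining case $k$ is bounded, and we now
know that $S_j=o(\sigma)$ on $[-1,0]$. If $\mathcal K$ acts on the $j$th bead, then $\beta=o(\sigma)$ by
\eqref{Contra}. Lemma~\ref{SurgLem} therefore shows that $\hat V$ has zero initial data at the time of the
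jump. By uniqueness, $\hat V=0$.
\end{proof}

\subsection{The Lattice System}
Let $h_j$ be the value of $H$ at the $j$th bulge.

\begin{lemma}\label{Static}
We have $F_{j+1}-F_j=O(S)$, $h_j-h_{j-1}=2\Lambda J_j+O(S)$, and
\[
 v_j=v(h_j,F_j)+O(S),\qquad X_j-X_{j-1}=\tfrac12\big(\ell(h_{j-1},F_j)+\ell(h_j,F_j)\big)+O(S).
\]
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{ODE}. Indeed $|J-J_j|\le CSu$ between the bulges adjacent to $x_j$,
and $\int d\zeta=2\Lambda+O(1)$ there if $j\ne0$. For $j=0$ we have $h_0=h_{-1}$ and $J_0=0$.

Between $x_j$ and the $j$th bulge, $|H-h_j|\le CS\log(C/u)$, which has integral $O(S)$. Compare this half of
the bead with the half period of the unduloid of mean curvature $h_j$ and neck radius $a_j$. By \eqref{VarW},
their lengths, volumes and first moments agree up to $O(S)$. The force of that unduloid is
$F_j+O(Sa_j^2\log(1/a_j))$, and by Lemma~\ref{Und}(a) the difference is negligible. The other half of the
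bead is treated in the same way.

The two neck radii differ by $O(S)$. By \eqref{VarW}, such a difference changes $u$ by $O(S)$, $\theta$ by
$O(S/s)$, and the axial distance to the bulge by $O(S\log(C/s))$. So the two halves have the same volume and
the same moment about the bulge, up to $O(S)$. Hence $X_j$ lies within $O(S)$ of the bulge, and the lemma
follows.
\end{proof}

With $(\bar v,\bar\ell)=\cU(1,\beta)$, define $\xi_j$, $\gamma_j$ and $\eta_j$ by
\begin{gather*}
 v_j=\bar v+8\beta\Lambda\xi_j,\qquad X_j-X_{j-1}=\bar\ell+\beta\Lambda(2\gamma_j+\xi_j+\xi_{j-1}),\\
 \eta_j=\gamma_j-\tfrac14(\xi_j+\xi_{j-1}).
\end{gather*}
Thus $\gamma_j$ measures the gap between the two spheres that meet at $x_j$. At least one of $F_j,F_{j+1}$ is
comparable to $\beta$, so the mean of $\ell_F$ between them is $2\Lambda+O(1)$. Taking differences in
Lemma~\ref{Static} and using Lemma~\ref{Und}(a), we obtain
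\begin{equation}\label{Flux}
 J_j=-\tfrac\beta4(\xi_j-\xi_{j-1})+O(S/\Lambda),\qquad
 F_{j+1}-F_j=\beta(\gamma_{j+1}-\gamma_j)+O(S/\Lambda).
\end{equation}

By \eqref{Vbound}, $\dot x_j=-V_s/\theta_s=O(S/a_j)$. So $\dot m_j=J_j+f_j+O(\beta S)$. Differentiating the
definition of $X_j$ gives
\[
 v_j\dot X_j=(x_{j+1}-X_j)\dot m_{j+1}+(X_j-x_j)\dot m_j-\int(J+f)\,dx .
\]
Here $dx=u\cos\theta\,d\zeta$ and $u\cos\theta=w+O(a+\beta^{1/2}u^2)$, where $a$ is the radius of the nearer
neck. By \eqref{ODE}, $\int J\,dx=F_j-F_{j+1}+O(S/\Lambda)$. By the choice of $\varphi$,
$\int f\,dx=f_j+f_{j+1}+O(S/\Lambda)$. Since $v_j$ and the two distances above are $16/3$ and $2$ up to
$O(\beta^{1/2})$, it follows from \eqref{Flux} that
\[
 \dot X_j-\tfrac3{16}(\dot m_j+\dot m_{j+1})=\tfrac{3\beta}{16}(\eta_{j+1}-\eta_j)+O(S/\Lambda).
\]
The difference of the left side between $j$ and $j-1$ is $2\beta\Lambda\dot\eta_j$. Put $\tau=t/32\Lambda$, and
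let $\nabla$ and $\Delta$ now denote first and second differences in $j$. We have shown that
\begin{equation}\label{Lattice}
 \xi_\tau=-\Delta\xi+\tfrac4\beta(f_{j+1}-f_j)+\nabla\mathcal E_1,\qquad
 \eta_\tau=3\Delta\eta+\nabla\mathcal E_2,\qquad |\mathcal E_i|\le\frac{CS}{\beta\Lambda}.
\end{equation}
Let $\mathbf 1_i$ be the unit vectors of $\ell^2(\Z)$. By Lemma~\ref{SurgLem}, the jump of $(\xi,\eta)$ at
$\tau=0$ is
\begin{equation}\label{Jump}
 (0,\alpha_0\mathbf 1_0)+O\big(\Lambda^{-1/2}+S_{0,-1}/\beta\Lambda\big)\ \text{ in }\ell^2,\qquad
 \alpha_0=(\tilde a-a)/\beta\in[0,\tfrac12].
\end{equation}

\subsection{Closing a Neck}

\begin{prop}[small scales]\label{Small}
Let $\beta$ be small, and then $R_0$ and $K$ large. For $|z|\le R_0$, every admissible solution of stage
{\rm(II)} satisfies
\[
 S_j\le C\beta\Lambda^{1/2},\qquad |H-1|\le C\beta\Lambda^{3/2},\qquad 0.3\,\beta\le F_j\le2.7\,\beta,
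\]
except that for $j=0$ and $t\le0$ the lower bound is $F_0\ge(0.99-\mu)\beta$. Moreover
$F_0(0)\le(1.01-0.96\mu)\beta$.
\end{prop}

\begin{proof}
Here $o(1)$ refers to $K\to\infty$ with $\beta$ and $R_0$ fixed. By Proposition~\ref{Large}(c) and the
pigeonhole principle, there is $R\in[M^{1/2},M/8]$ such that $E+\Phi$ gives mass $o(1)$ to
$\{R/4\le|z|\le8R\}$. By Lemma~\ref{Local}(b), $\sum S_{j,k}^2=o(1)$ over $\{R/2\le|z|\le4R\}$. Write
$Y=(\xi,\eta)$. On $\{R\le|z|\le2R\}$, Lemma~\ref{Local} shows that $Y$ differs from a constant $\bar Y$ by $o(R)$
in $L_2$. By \eqref{Osc} we have $\bp_j=\bP_K+o(1)=(1,\beta)+o(1)$ there, so $\bar Y=o(1)$.

Let $\|\cdot\|$ be the $L_2$ norm on $\{|z|\le2R\}$ for counting measure times $d\tau$. Fix a small $\varepsilon$ in
Proposition~\ref{Fast}, take $\ell^2$ norms, use \eqref{Flux}, and absorb the terms containing $S$. This gives
\begin{equation}\label{Snorm}
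 \|S\|\le C\beta(1+\|\nabla Y\|).
\end{equation}

Let $\tilde Y$ be $Y-\bar Y$ times a smooth cutoff function for $\{|z|\le R\}$ supported in $\{|z|<2R\}$. It
satisfies \eqref{Lattice} and \eqref{Jump} with additional errors. These are either $o(1)$ in
$L_1(d\tau;\ell^2)$, or differences of terms that are $o(1)$ in $L_2$. A solution of
$y_\tau=\pm c\Delta y+\nabla g_1+g_2$ which vanishes at $\tau=\mp\infty$ satisfies the energy estimate
\[
 \sup_\tau\|y\|_{\ell^2}+\|\nabla y\|_{L_2}\le C\big(\|g_1\|_{L_2}+\|g_2\|_{L_1(\ell^2)}
 +\|\text{jump of }y\|_{\ell^2}\big).
\]
Hence $\|\nabla Y\|\le C+C\|S\|/\beta\Lambda$. With \eqref{Snorm} we get $\|S\|\le C\beta$, and so
$S_{j,k}\le C\beta\Lambda^{1/2}$. Now apply the energy estimate to the difference between $\tilde Y$ and the
solution of \eqref{Lattice}, \eqref{Jump} without error terms. For $|z|\le R$ and large $K$, we find that $\xi$ is
bounded and that $\gamma=\gamma^*+O(\Lambda^{-1/2})$, where
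\[
 \gamma^*(\tau)=-\mu\int_\tau^\infty\psi(\tau')\,\ee^{(\tau'-\tau)\Delta}\mathbf c\,d\tau'
 +1_{\{\tau>0\}}\,\alpha_0\,\ee^{3\tau\Delta}\mathbf 1_0,\qquad
 \mathbf c=\mathbf 1_0-\tfrac12(\mathbf 1_2+\mathbf 1_{-2}).
\]
Lemmas~\ref{Static} and \ref{Und}(a) then give $h_j-1=-\frac12\beta\Lambda\xi_j+O(\beta\Lambda^{1/2})$ and
\[
 F_j/\beta=1+\gamma_j^*+O(\Lambda^{-1/2}).
\]
The bound on $H$ follows from $|H-h_j|\le C\Lambda S$. We take $\beta$ so small that the last error is below
$0.01$.

The discrete heat kernel is positive, even, largest at $0$, and has sum $1$. So for $\tau\ge0$,
\[
 -\tfrac12\le(\ee^{\tau\Delta}\mathbf c)_j\le\tfrac13\quad(j\ne0),\qquad
 \max(0,1-4\tau)\le(\ee^{\tau\Delta}\mathbf c)_0\le1 .
\]
Thus $\gamma_j^*\le\frac32$ for all $j$, and $\gamma_j^*\ge-\frac23$ for $j\ne0$. Also $\gamma_0^*\ge-\mu$ and
$\gamma_0^*(0)\le-0.96\mu$. It remains to bound $F_0$ from below after the jump. For $\tau\ge0.01$ we have
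$\gamma_0^*\ge0$. For $0<\tau\le0.01$ we have $\gamma_0^*(\tau)\ge\gamma_0^*(0^+)-0.11$, while
$F_0(0^+)\ge0.49\beta$ by the definition of $\mathcal K$. In both cases $F_0\ge0.3\beta$.
\end{proof}

\section{Pinch--Off of Unduloids and Cylinders}

We now fix $\beta$, $R_0$ and $K$ so that Propositions~\ref{Large} and \ref{Small} improve, by a fixed margin,
every inequality required in stages (I) and (II).

\subsection{The Continuation Argument}
We use the Leray--Schauder fixed point index; see \cite{GD}. Consider a continuous, locally compact map into a
Banach space, defined on an open subset of the product of a compact interval with that space. If its set of
fixed points is compact, then the index is the same for all values of the parameter. The index depends only on
the map near its fixed points. It is $0$ if there are none, and it is $\pm1$ if there is exactly one and $1$ is
not an eigenvalue of the derivative there.

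\begin{prop}[degeneration of the central neck]\label{Degree}
For all $N\ge M^{2K+2}$ and $T\ge N^2$, the infimum of $\min_{-R_0^2\le t\le0}a_0(t)$ over the admissible
solutions of stage {\rm(II)} is zero. In particular, such solutions exist.
\end{prop}

\begin{proof}
Suppose not. Let $\mathcal X$ be the affine space of even $2L$--periodic functions $w\in bc^{4+\alpha}$ with
$\int_0^Lw=Nv(\bp^*)$. For each stage, consider the parameters and initial values $w(-T)\in\mathcal X$ whose
solution exists on $[-T,T]$, has $N$ beads, and meets the requirements of that stage. They form an open set. On it
the map $w(-T)\mapsto w(T)$ is continuous and, by parabolic smoothing, locally compact. Its fixed points are the
admissible solutions.

By our assumption, all necks of all admissible solutions are bounded below. So the slopes are bounded, and
interior estimates bound the solutions in every $C^i$ norm. Limits again have $N$ beads, because $1-2HF$ is
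bounded below. They satisfy the strict inequalities by Propositions~\ref{Large} and \ref{Small}. Hence the fixed
point sets are compact, and the index is constant in each stage.

At $\lambda=0$ in stage (I), area decreases, so an admissible solution is an equilibrium. It equals $u^*$, since
$\cU$ is injective. The linearized operator is symmetric for the $H^{-1}$ inner product of the surface, and so its
spectrum is real. An element of its kernel is even and changes $H$ by a constant. By ODE uniqueness it comes from
a variation $\partial\bp$ of the unduloid. Periodicity and the volume constraint give $\cU'\partial\bp=0$, so
$\partial\bp=0$. The index in stage (I) is therefore $\pm1$.

At $(\lambda,\mu)=(1,0)$ the two stages have the same admissible solutions. Indeed, one of stage (I) is thin for
$|z|\le R_0$, with $a_0>\beta/2$, by Proposition~\ref{Large}(b). One of stage (II) has $F_0\ge0.99\beta$ on
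$[-R_0^2,0]$, by Proposition~\ref{Small}. So it does not jump, and it is regular everywhere by
Proposition~\ref{Large}(b). Near these solutions $\mathcal K$ is the identity. Hence the index in stage (II) is
also $\pm1$.

But at $\mu=2$, Proposition~\ref{Small} would give $F_0(0)<0$, whereas $F>0$ at a neck. So there is no admissible
solution, and the index is $0$. This is a contradiction.
\end{proof}

\subsection{Pinch--Off}
We are now ready to prove the main results.

\begin{thm}[ancient solutions that pinch off]\label{Anc}
Let $u^*$ be the profile of any unduloid, with least period $\ell^*$ and a neck at $x=0$. For every sufficiently
large integer $N$ there is a smooth solution of \eqref{SDF} on $-\infty<t<0$, given by a positive, even,
$2N\ell^*$--periodic profile $u$, with the following properties.
\begin{itemize}
\item[(i)] $u(\cdot,t)\to u^*$ in $C^\infty$ as $t\to-\infty$.
\item[(ii)] $a(t):=u(0,t)\le C|t|^{1/2}$. In particular, the surface pinches off at $t=0$.
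\item[(iii)] As $t\to0$, the profile converges to a positive function, smoothly on compact subsets of
$\R\setminus2N\ell^*\Z$.
\item[(iv)] $H$ stays between two positive constants, and $u(a(t)x,t)/a(t)\to\cosh x$ locally smoothly as
$t\to0$.
\end{itemize}
\end{thm}

\begin{proof}
The statement is invariant under dilations. So we may take for $u^*$ the unduloid of section 3 with the given
eccentricity. By Proposition~\ref{Degree} there are admissible solutions $u_i$ of stage (II) with $T_i\to\infty$
and $\min_{[-R_0^2,0]}u_i(0,\cdot)\to0$. They solve \eqref{SDF} on $[-T_i,0]$, and all their beads are regular on
$[-T_i,-R_0^2]$. A subsequence converges locally smoothly to a solution $u$ on $(-\infty,-R_0^2]$. Extend $u$ to
its maximal time $t^+$. If $t^+>0$, then continuous dependence would bound $u_i(0,\cdot)$ from below on
$[-R_0^2,0]$. Hence $t^+\le0$.

By continuous dependence again, $u$ inherits the bounds of Propositions~\ref{Large} and \ref{Small} for $t<t^+$.
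By \eqref{asq}, $a^2$ is Lipschitz. If its limit at $t^+$ were positive, then $u$ would be bounded below and bounded
in every $C^i$ norm, and the solution would continue. So $a(t)^2\le C(t^+-t)$.

All other necks stay bounded below. Near the central neck $\cos\theta\asymp a/u+u$, so that
$|x|\le C(a\log(1/a)+u^2)$. Thus, away from $2L\Z$ and for $t$ near $t^+$, both $u$ and $\cos\theta$ are bounded
below. Interior estimates now give (iii). The bounds on $H$ hold on regular and on thin beads. By \eqref{ODE},
$W(as)/a\to1+is$, which is the catenoid; this gives (iv).

Finally, $u$ has finite total dissipation by Proposition~\ref{Large}(c), and its orbit for $t\le-R_0^2$ is
precompact in $C^\infty$. Each limit point as $t\to-\infty$ is therefore an unduloid with $N$ beads in $[0,L]$ and
the volume of $u^*$. By Lemma~\ref{Und}(a) it is $u^*$. A time translation makes $t^+=0$.
\end{proof}

\begin{thm}[pinch--off of perturbed cylinders]\label{Cyl}
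Let $r>0$, $k\in\mathbb N$ and $\varepsilon>0$. For every sufficiently large $P$ there is a smooth, even,
$P$--periodic function $\rho_0(x)$ with $\|\rho_0\|_{C^k(\R)}<\varepsilon$ for which the following holds. The surface
diffusion flow starting from the surface of radius $r+\rho_0$ has a finite maximal time $t^+$, and it consists of
smooth embedded graphs over $\mathcal C_r$. As $t\to t^+$, the radius tends to zero at the points $x\in P\Z$ and
converges smoothly to a positive limit elsewhere.
\end{thm}

\begin{proof}
Choose an unduloid with $H=1/r$ and with eccentricity so small that $\|u^*-r\|_{C^k}<\varepsilon/2$. Let
$N=\lfloor P/2\ell^*\rfloor$. Dilate the solution of Theorem~\ref{Anc} by the factor $P/2N\ell^*$, which tends to $1$
as $P\to\infty$, and start it at a sufficiently negative time.
\end{proof}

\begin{rem}
(a) In the normalization of \cite{LS16} the period is $2\pi$. After a dilation, Theorem~\ref{Cyl} says that for all
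$r<r(k,\varepsilon)$ the cylinder $\mathcal C_r$ has a $2\pi$--periodic perturbation which pinches off and satisfies
$r^{i-1}\|\partial_x^i\rho_0\|_\infty<\varepsilon$ for $i\le k$.
\smallskip\\
(b) The two theorems cover every equilibrium in the phase space of \cite{LS16}, axisymmetric or not. Such an
equilibrium is quasi--isometric to a cylinder, so the bounded harmonic function $H$ is constant. It is positive,
since a solid cylinder contains no properly embedded minimal surface. By Korevaar, Kusner, and Solomon \cite{KKS}, a
properly embedded surface of nonzero constant mean curvature in a solid cylinder is a surface of revolution. Hence
every equilibrium is a cylinder or an unduloid, and it is a uniform $C^k$ limit of surfaces that pinch off.
\smallskip\\
(c) Our period grows as $\varepsilon\to0$. We do not know whether each fixed $r<1$ admits arbitrarily small
$2\pi$--periodic perturbations that pinch off. Nor do we know whether an open set of perturbations develops the
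conical neck of \cite{BBW,Wh26}, as the computations suggest.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AL} M.~Avellaneda, F.-H.~Lin, \emph{Compactness methods in the theory of homogenization},
Comm. Pure Appl. Math. 40 (1987).
\bibitem{BBW} A.~Bernoff, A.~Bertozzi, T.~Witelski, \emph{Axisymmetric surface diffusion: dynamics and stability
of self-similar pinchoff}, J. Stat. Phys. 93 (1998).
\bibitem{CFM} B.~Coleman, R.~Falk, M.~Moakher, \emph{Space-time finite element methods for surface diffusion with
applications to the theory of the stability of cylinders}, SIAM J. Sci. Comput. 17 (1996).
\bibitem{CoT} J.-M.~Coron, E.~Tr\'elat, \emph{Global steady-state controllability of one-dimensional semilinear
heat equations}, SIAM J. Control Optim. 43 (2004).
\bibitem{EMS} J.~Escher, U.~Mayer, G.~Simonett, \emph{The surface diffusion flow for immersed hypersurfaces},
SIAM J. Math. Anal. 29 (1998).
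\bibitem{GD} A.~Granas, J.~Dugundji, \emph{Fixed Point Theory}, Springer, 2003.
\bibitem{KKS} N.~Korevaar, R.~Kusner, B.~Solomon, \emph{The structure of complete embedded surfaces with constant
mean curvature}, J. Differential Geom. 30 (1989).
\bibitem{LSS} J.~LeCrone, Y.~Shao, G.~Simonett, \emph{The surface diffusion and the Willmore flow for uniformly
regular hypersurfaces}, Discrete Contin. Dyn. Syst. Ser. S 13 (2020).
\bibitem{LS13} J.~LeCrone, G.~Simonett, \emph{On well-posedness, stability, and bifurcation for the axisymmetric
surface diffusion flow}, SIAM J. Math. Anal. 45 (2013).
\bibitem{LS16} J.~LeCrone, G.~Simonett, \emph{On the flow of non-axisymmetric perturbations of cylinders via
surface diffusion}, J. Differential Equations 260 (2016); arXiv:1506.01006.
\bibitem{Mu} W.~Mullins, \emph{Theory of thermal grooving}, J. Appl. Phys. 28 (1957).
\bibitem{NM} F.~Nichols, W.~Mullins, \emph{Morphological changes of a surface of revolution due to
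capillarity-induced surface diffusion}, J. Appl. Phys. 36 (1965).
\bibitem{Si} L.~Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem{So} V.~Solonnikov, \emph{On boundary value problems for linear parabolic systems of differential
equations of general form}, Proc. Steklov Inst. Math. 83 (1965).
\bibitem{Wh12} G.~Wheeler, \emph{Surface diffusion flow near spheres}, Calc. Var. Partial Differential Equations
44 (2012).
\bibitem{Wh26} G.~Wheeler, \emph{Pinchoff by surface diffusion}, arXiv:2608.21882 (2026).
\bibitem{Whi} G.~Whitham, \emph{Linear and Nonlinear Waves}, Wiley, 1974.
\end{thebibliography}
\end{document}
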